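# The spectrality axiom holds for all smooth Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectral invariants of every smooth Hamiltonian on every closed symplectic manifold are actions of capped periodic orbits. This removes the nondegeneracy hypothesis from Usher's spectrality theorem and solves a problem of Oh. We prove the same for Novikov homology of arbitrary smooth closed 1-forms. Coefficients may lie in any commutative Noetherian ring.

## 1. Introduction

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold. Put
$$\Gamma=\pi_2(M)/(\ker\omega\cap\ker c_1),\qquad G=\omega(\Gamma)\subset\mathbb R .$$
A smooth function $H\colon S^1\times M\to\mathbb R$ defines the action functional
$$\mathcal A_H([\gamma,w])=-\int w^*\omega-\int_0^1H(t,\gamma(t))\,dt$$
on the $\Gamma$-cover of the space of contractible loops. Its set of critical values is $\operatorname{Spec}(H)$.

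Let $a$ be a nonzero Floer (equivalently, quantum) homology class. If $H$ is nondegenerate, the spectral number $\rho(H;a)$ is the infimum of the action levels of the Floer cycles representing $a$. For general $H$ it is defined by $C^0$-continuity. The *spectrality axiom* asserts that $\rho(H;a)\in\operatorname{Spec}(H)$.

### Previous results

Spectrality was known in two general situations.

* **$G$ is discrete and $H$ is arbitrary.** This is due to Schwarz [S] in the aspherical case and to Oh [O1, Theorem 7.1] in the rational case.
* **$H$ is nondegenerate and $G$ is arbitrary.** This is due to Usher [U] and, for strongly semipositive manifolds, to Oh [O2]. Usher proves that in any filtered Floer–Novikov complex over a Noetherian ring, the infimum defining the spectral number of a nonzero class is finite and attained.

Usher's theorem was later refined to a theory of barcodes over fields [UZ], and applied with bulk deformations [FOOO] and with integer coefficients [BX]. In some settings, degenerate Hamiltonians with isolated orbits have finite models built from local Floer homology [Sh].

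If $G$ is dense, then $\operatorname{Spec}(H)$ is a dense set of measure zero. Spectrality therefore does not pass to limits by continuity. Oh [O2, §1] posed the problem of proving or disproving the axiom for degenerate $H$, and suspected that it fails when the degeneracy is severe. To my knowledge the problem has remained open.

### New results

Throughout, $R$ is a commutative Noetherian coefficient ring. The standard properties of Floer theory that we use are listed in §5.

**Theorem A.** *For every closed $(M,\omega)$, every smooth $H$ and every nonzero class $a$, there is a capped 1-periodic orbit $\bar x$ of $H$ with*
$$\rho(H;a)=\mathcal A_H(\bar x).$$
*If $a$ is homogeneous of Conley–Zehnder degree $j$, then $\bar x$ can be chosen so that its mean index satisfies $|\hat\mu(\bar x)-j|\le n$.*

No assumption is made on the periods of $\omega$ or on the set of periodic orbits.

**Theorem B.** *Let $\beta$ be a smooth closed 1-form on a closed connected manifold $X$.*

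1. *The form $\beta$ is exact on a neighbourhood of its zero set.*
2. *Suppose $\beta$ lifts to $dF$ on an abelian cover of $X$. Then the spectral number $\rho(F;a)$ of every nonzero Novikov homology class $a$ is a critical value of $F$.*

To state the underlying algebraic result, let $A$ be a commutative Noetherian ring and $G\le\mathbb R$ any subgroup. A *level function* on an $A$-module $W$ is a map $\ell\colon W\to\mathbb R\cup\{-\infty\}$ satisfying
$$\ell(0)=-\infty,\qquad \ell(v+w)\le\max\{\ell(v),\ell(w)\},\qquad \ell(qw)\le\ell(w)\quad(q\in A).$$
Call $(W,\ell)$ *admissible* if $W$ is finitely generated and the finite values of $\ell$ form a bounded set. Write $K(W)$ for the closure of that set.

Let $W((G))$ be the module of formal sums $\sum_{g\in G}w_gT^g$ having, for each $C$, only finitely many nonzero terms with $g<C$. Extend $\ell$ to it by
$$\ell\Big(\sum w_gT^g\Big)=\max_g\big(\ell(w_g)-g\big).$$

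**Theorem C.** *Let $W$ be admissible and let $B\subset W((G))$ be an $A[G]$-submodule. For every $x\in W((G))$,*
$$\inf_{b\in B}\ell(x-b)\in (K(W)+G)\cup\{-\infty\}.$$

Usher's approximation theorem [U, Theorem 2.5] treats free modules $W$ whose level function is given by finitely many weights on a basis. In that case the infimum is attained.

Degenerate Hamiltonians lead us to level functions that may take infinitely many values, and then attainment can fail. For example, take $A=W=\mathbb Z$, $\ell(w)=|w|_2$ for $w\neq0$, $B=3W((G))$ and $x=1$. The infimum is $0$ and is not attained. Theorem C says that the conclusion about its *value* survives.

We prove Theorem C in §2. In §3 we deduce a spectrality theorem for limits of Floer–Novikov complexes of unbounded rank. In §4 we show that a smooth multivalued function has a single-valued branch near its critical set. Sections 5 and 6 combine these results.

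Splitting Floer operators into a low-energy part and a remainder is a familiar idea from local Floer homology [Fl, GG, Sh]. The use of finitely many generators for leading terms, in Step 3 of §2, follows [U].

## 2. Proof of Theorem C

If $U$ is admissible, then $K(U)$ is nowhere dense. Otherwise $\ell$ would have a strictly increasing sequence of values, and the corresponding sublevel sets would form a strictly ascending chain of submodules.

### Windows and models

A *window* is an interval $I=[\mu,\lambda)$, of *width* $\lambda-\mu>0$. For a module $N$ with a level function, put
$$N^{<t}=\{\ell<t\},\qquad N[I]=N^{<\lambda}/N^{<\mu}.$$
A nonzero element of $N[I]$ has a well-defined level, which lies in $I$. For $\mu\le\mu'$ and $\lambda\le\lambda'$ there is a *transition map* $N[\mu,\lambda)\to N[\mu',\lambda')$.

For admissible $U$ we have
$$U_G[I]:=U((G))[I]=\bigoplus_{g\in G}U[I+g]\,T^g .$$
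We call $b_g\in U[I+g]$ the *components* of $b=\sum b_gT^g$.

Give $Q=W((G))/B$ the quotient level function, that is, the infimum of the levels of representatives. We must show that its finite values lie in $K(W)+G$.

A *model of width $r>0$* consists of an admissible module $U$ with $K(U)\subset K(W)+G$, together with $A$-linear surjections
$$\pi\colon U_G[I]\to Q[I]$$
for all windows of width at most $r$. These maps must commute with the transition maps and with multiplication by each $T^g$. The module $W$ itself gives a model.

Elements of $\ker\pi$ are called *relations*. For $\mu<\nu<\lambda\le\mu+r$ they have two properties.

**(a)** *Every relation in $[\nu,\lambda)$ lifts to a relation in $[\mu,\lambda)$.* Indeed, the image under $\pi$ of an arbitrary lift lies in $Q[\mu,\nu)$. It can be cancelled using surjectivity of $\pi$ in $[\mu,\nu)$.

**(b)** *An element of $U_G[\mu,\nu)$ is a relation if and only if it is a relation in $[\mu,\lambda)$.* This holds because $Q[\mu,\nu)\to Q[\mu,\lambda)$ is injective.

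We may always decrease the width of a model. We also use two other operations.

*Cutting.* Choose $t_0<\dots<t_m$ outside $K(U)$, with $K(U)\subset(t_0,t_m)$. Decrease $r$ below the distance from these points to $K(U)$, and replace $U$ by
$$\bigoplus_iU_i,\qquad U_i=U[t_{i-1},t_i).$$
Direct sums carry the maximum of the level functions. A window of width at most $r$ either misses $K(U)$ or lies in a single interval $(t_{i-1},t_i)$. So the window modules and transition maps are unchanged.

*Shifting.* After cutting, subtract an element $g_i\in G$ from the level function of $U_i$. This only reindexes the summands of $U_G[I]$: the new $uT^g$ is the old $uT^{g+g_i}$.

**Proposition 2.1.** *There is a model with no nonzero relations.*

This implies Theorem C. Let $x\in Q$ have finite level $c$, and let $y\in U_G[c-r/2,c+r/2)$ correspond to the class of $x$. For every $\nu$ in this window, $x$ and $y$ vanish simultaneously in $[\nu,c+r/2)$. Hence
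$$c=\ell(y)\in K(U)+G\subset K(W)+G.$$

### Proof of Proposition 2.1

The *ideal* of a model is the annihilator in $A$ of all its relations. The operations above do not decrease it. Choose a model whose ideal $\mathfrak a$ is maximal among the ideals of models.

Suppose $\mathfrak a\ne A$, and let $\mathfrak p$ be a prime minimal over $\mathfrak a$. We shall construct a model whose ideal contains both $\mathfrak a$ and an element outside $\mathfrak p$.

Call an element of a module *negligible* if some $q\notin\mathfrak p$ kills it. Define the level function
$$\ell_{\mathfrak p}(u)=\inf_{q\notin\mathfrak p}\ell(qu).$$
Its finite values lie in $K(U)$, and $\ell_{\mathfrak p}(qu)=\ell_{\mathfrak p}(u)$ for $q\notin\mathfrak p$. The class of $u$ in $U[\mu,\lambda)$ is negligible exactly when $\ell_{\mathfrak p}(u)<\mu$. Otherwise $\ell_{\mathfrak p}(u)$ lies in $[\mu,\lambda)$ and depends only on that class.

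**Step 1.** *After halving the width, there is a finite set $S\subset K(U)$ such that*
$$\ell_{\mathfrak p}(b_g)\in S\quad\text{for every non-negligible component }b_g\text{ of a relation.}\tag{1}$$

Let $S$ be the set of finite values of $\ell_{\mathfrak p}$ on
$$Y=\{u\in U:\ \ell(qu)<\ell_{\mathfrak p}(u)-r/2\ \text{ for all }q\in\mathfrak a\}.$$
To see that $S$ is finite, choose a finite set $\mathcal T$ meeting $[s-r/2,s]$ for every $s\in K(U)$. For $t\in\mathcal T$ put
$$X_t=\{u\in U:\mathfrak au\subset U^{<t}\}/U^{<t}.$$
This is a finitely generated $A/\mathfrak a$-module. Since $\mathfrak p$ is minimal over $\mathfrak a$, the localization $(X_t)_{\mathfrak p}$ has finite length.

For $s\ge t$, the submodule $\{\ell_{\mathfrak p}\le s\}$ of $X_t$ is the full preimage of its localization. Therefore $\ell_{\mathfrak p}$ takes only finitely many values $\ge t$ on $X_t$. Every element of $S$ is such a value for some $t\in\mathcal T$, so $S$ is finite.

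Now let $b$ be a relation in a window $[\mu,\lambda)$ of width at most $r/2$. By (a), lift it to a relation in $[\lambda-r,\lambda)$, with components represented by $u_g\in U$. Then $\mathfrak au_g\subset U^{<\lambda+g-r}$. If $b_g$ is non-negligible, then $\ell_{\mathfrak p}(u_g)\ge\lambda+g-r/2$. Thus $u_g\in Y$, which proves (1).

**Step 2.** *We may assume that distinct points of $S$ are distinct modulo $G$.*

Cut so that the points of $S$ lie in different pieces. Then shift the pieces so that points of $S$ in the same coset of $G$ coincide. Each new component of a relation is a finite direct sum of old components, and $\ell_{\mathfrak p}$ of such a sum is the maximum over its summands. Hence (1) holds for the shifted set $S$. We again write $U$ and $r$ for the current module and width.

**Step 3: splitting relations into single components.** For $s\in S$ let
$$L_s=\{u\in U^{<s+r/2}:\ uT^0\text{ is a relation in }[s,s+r/2)\}.$$
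The image of each $u\in L_s$ in $Q[s-r/2,s+r/2)$ has level less than $s$. The set $S$ is finite and each $L_s$ is finitely generated. So there is $\eta\in(0,r/2)$ such that, for every $s$, all these images have level less than $s-\eta$. Using (b), we get
$$u\in L_s\cap U^{<\lambda},\quad [\mu,\lambda)\subset[s-\eta,s+\eta]\quad\Longrightarrow\quad uT^0\text{ is a relation in }[\mu,\lambda).\tag{2}$$

*Claim. Let $b$ be a relation in a window $I=[\mu,\lambda)$ of width at most $\eta$. There is $q\notin\mathfrak p$ such that each nonzero component $qb_g$ is represented by an element of $L_s$, for some $s\in S\cap(I+g)$.*

We use induction on the number of nonzero components. After multiplying by an element outside $\mathfrak p$, we may assume that every nonzero component is non-negligible.

Suppose $b\ne0$. By (1) and Step 2, the numbers $\ell_{\mathfrak p}(b_g)-g$, for $b_g\neq0$, are pairwise distinct. Let the largest be $\nu=s-g$, where $s=\ell_{\mathfrak p}(b_g)\in S\cap(I+g)$. Choose $q\notin\mathfrak p$ such that $qb_hT^h$ has level less than $\nu$ for every $h\ne g$.

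The image of $qb$ in $[\nu,\lambda)$ is then the single term $qb_gT^g$. So if $u$ represents $b_g$, then $quT^0$ is a relation in $[s,\lambda+g)$. By (b), $qu\in L_s$. By (2), $qb_gT^g$ is a relation in all of $I$. Applying the induction hypothesis to $qb-qb_gT^g$ proves the claim.

**Step 4.** *There is a model whose ideal contains $\mathfrak a$ and all of whose relations are negligible.*

For $s\in S$, choose $t_s^-<s<t_s^+$ outside $K(U)$ and within $\eta$ of $s$, with the intervals $[t_s^-,t_s^+]$ disjoint. Cut so that each $U_s=U[t_s^-,t_s^+)$ is one of the pieces, and take the new width $r'\le\eta$.

Replace $U_s$ by its quotient by the image of $L_s\cap U^{<t_s^+}$, with the quotient level function. The finite levels of this quotient lie in the closed set $K(U_s)$. Call the resulting direct sum $U'$.

For $I=[\mu,\lambda)$ of width at most $r'$, the map $U[I]\to U'[I]$ is surjective. If $I\subset(t_s^-,t_s^+)$, its kernel is the image of $L_s\cap U^{<\lambda}$. For all other $I$ it is injective. By (2), $\pi$ descends to $U'_G[I]$, so $U'$ is a model.

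The relations of $U'$ are the images of those of $U$, so $\mathfrak a$ kills them. A window of width at most $r'$ containing $s$ lies in $(t_s^-,t_s^+)$. The claim therefore shows that every relation of $U'$ is negligible.

**Step 5: a common annihilator.** Choose a finite set $\mathcal T'$ meeting every closed interval of length $r'/2$ that comes within distance $r'$ of $K(U')$. For $t\in\mathcal T'$, the negligible elements of $U'/U'^{<t}$ form a finitely generated submodule. A single $q_0\notin\mathfrak p$ therefore kills all these submodules.

Let $b$ be a relation of $U'$ in a window $[\mu,\lambda)$ of width at most $r'/2$. Lift it to a relation in $[\lambda-r',\lambda)$, with components represented by $u_g$. If $b_g\ne0$, then $[\mu+g,\lambda+g)$ meets $K(U')$, so we can choose
$$t\in\mathcal T'\cap[\lambda+g-r',\ \lambda+g-r'/2].$$
By Step 4, $u_g$ is negligible modulo $U'^{<t}$. Hence $\ell(q_0u_g)<t\le\mu+g$. It follows that $q_0b=0$.

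The ideal of the model $U'$ of width $r'/2$ thus contains $\mathfrak a$ and $q_0\notin\mathfrak a$. This contradicts maximality. So $\mathfrak a=A$, and all relations vanish. ∎

## 3. Limits of Floer–Novikov complexes

In this section $G$ is countable and $\Lambda=A((G))$.

A *based complex* is a chain complex of $\Lambda$-modules $C_j=V_j((G))$, where $V_j$ is a free $A$-module with a finite basis whose elements are assigned real levels. The level of a vector in $V_j$ is the largest level of a basis element occurring in it. We require $\ell(\partial x)\le\ell(x)$. An ungraded complex is included by repeating it in every degree.

The spectral number of a class $a$ is $\inf\{\ell(z):[z]=a\}$. By [U, Theorem 2.5] this infimum is attained, so it is finite when $a\ne0$.

A linear map $P$ has *shift at most $s$* if $\ell(Px)\le\ell(x)+s$ for all $x$. It is *constant* if it is the coefficientwise extension of an $A$-linear map between the modules $V_j$.

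**Theorem 3.1.** *Let $(C^k,\partial_k)$, $k\geq 0$, be based complexes, and let $\Phi_k\colon C^k\to C^{k+1}$ be $\Lambda$-linear quasi-isomorphisms. Suppose there are $\varepsilon>0$ and a summable sequence $\delta_k\ge0$ with the following properties.*

* **(L1)** *There is a constant map $d_k$ such that $\partial_k-d_k$ has shift at most $-\varepsilon$.*
* **(L2)** *There is a constant map $\phi_k$ of shift at most $\delta_k$ such that $\Phi_k-\phi_k$ has shift at most $-\varepsilon$.*
* **(L3)** *For every cycle $z\in C^{k+1}$, there are a cycle $z'\in C^k$ and a chain $y\in C^{k+1}$ with $\Phi_kz'-z=\partial_{k+1} y$ and $\ell(z'),\ell(y)\le\ell(z)+\delta_k$.*

*Let $E_j^k$ be the set of levels of the basis of $C_j^k$. Let $\Sigma_j$ be the closed set of all limits of sequences $e_i\in E_j^{k_i}$ with $k_i\to\infty$. Assume that $\Sigma_{j+1}$ is nowhere dense.*

*Then, for $0\ne a\in H_j(C^0)$, the spectral numbers $\rho_k$ of the images of $a$ in $H_j(C^k)$ converge to a point of $\Sigma_j+G$.*

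The ranks of the $C^k$ may be unbounded. The idea of the proof is to transfer all the filtrations to the single module $V_j^0$.

*Proof.* By (L2) and (L3), $|\rho_{k+1}-\rho_k|\le\delta_k$. So $\rho_k$ converges to a real number $c$.

Discard initial terms so that $\Delta=\sum\delta_k<\varepsilon/8$. By Baire's theorem, we can choose $\theta\in(\varepsilon/4,\varepsilon/2)$ with
$$c+\theta\notin(\Sigma_{j+1}\cup E_j^0)+G.\tag{3}$$

Put $\Psi_k=\Phi_{k-1}\cdots\Phi_0$ and $\psi_k=\phi_{k-1}\cdots\phi_0$. Then $\psi_k$ has shift at most $\Delta$, and $\Psi_k-\psi_k$ has shift at most $\Delta-\varepsilon<-\theta$. For $x\in C_j^0$ define
$$m_k(x)=\inf_{y\in C^k_{j+1}}\max\big\{\ell(\psi_kx-d_ky),\ \ell(y)-\theta,\ \ell(x)-\theta\big\}.\tag{4}$$
This is a level function, and
$$\ell-\theta\le m_k\le\ell+\Delta.\tag{5}$$

Since $\psi_k$ and $d_k$ are constant, the minimization in (4) can be done one coefficient at a time. For a single coefficient the maximum takes only finitely many values, so a minimizer exists. We take $y_g=0$ when $x_g=0$. This gives
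$$m_k\Big(\sum x_gT^g\Big)=\max_g\big(m_k(x_g)-g\big),\tag{6}$$
and, for $0\ne v\in V_j^0$,
$$m_k(v)\in E_j^k\cup(E_{j+1}^k-\theta)\cup(E_j^0-\theta).\tag{7}$$

*The function $m_k$ computes $\rho_k$.* We claim that
$$\rho_k=\inf\{m_k(z):z\in C_j^0\text{ a cycle representing }a\}.\tag{8}$$
Consider the identity
$$\Psi_kz-\partial_ky=(\psi_kz-d_ky)+(\Psi_k-\psi_k)z-(\partial_k-d_k)y.\tag{9}$$
The last two terms have levels at most $\ell(z)-\theta$ and $\ell(y)-\theta$. Thus $\rho_k\le m_k(z)$ whenever $z$ represents $a$.

Conversely, let $z_k\in C^k$ represent the image of $a$. Apply (L3) repeatedly, and push the resulting bounding chains forward to $C^k$. We obtain a cycle $z\in C^0$ and a chain $y\in C^k$ with
$$\Psi_kz-\partial_ky=z_k,\qquad \ell(z),\ell(y)\le\ell(z_k)+2\Delta.$$
The cycle $z$ represents $a$, because $\Psi_k$ is a quasi-isomorphism. Since $\theta>2\Delta$, identity (9) shows that all three entries in (4) are at most $\ell(z_k)$. This proves (8).

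*Passing to the limit.* The equation $\Phi_k\partial_k=\partial_{k+1}\Phi_k$ shows that $\phi_kd_k-d_{k+1}\phi_k$ has shift at most $\delta_k-\varepsilon$. Moreover,
$$\psi_{k+1}x-d_{k+1}\phi_ky=\phi_k(\psi_kx-d_ky)+(\phi_kd_k-d_{k+1}\phi_k)y.$$
Using $\phi_ky$ in the definition of $m_{k+1}$ therefore gives $m_{k+1}\le m_k+\delta_k$.

So the functions $m_k+\sum_{i\ge k}\delta_i$ decrease pointwise to a level function $m$ satisfying (5). For fixed $x$, (5) shows that only a fixed finite set of exponents can contribute to the maximum in (6). Hence $m$ also satisfies (6). Interchanging two infima and using (8), we find
$$\inf_{[z]=a}m(z)=\inf_k\Big(\rho_k+\sum_{i\ge k}\delta_i\Big)=c.$$

By (5), $W=(V_j^0,m)$ is admissible. By (7),
$$K(W)\subset\Sigma_j\cup\big((\Sigma_{j+1}\cup E_j^0)-\theta\big).$$
Theorem C, applied with $B=\partial_0C^0_{j+1}$, gives $c\in K(W)+G$. By (3), $c\in\Sigma_j+G$. ∎

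## 4. Single-valued branches near a critical set

For a compact set $K\subset\mathbb R$, let $N_K(\delta)$ be the least size of a subset of $K$ that comes within $\delta$ of every point of $K$. Call $K$ *thin* if, for every $\alpha>0$, we have $N_K(\delta)=O(\delta^{-\alpha})$ as $\delta\to0$. Thin sets have measure zero, and finite unions of thin sets are thin.

We use Yomdin's quantitative Sard theorem [Y; YC, Chapter 9]: *the critical values of a $C^k$ function on a closed ball in $\mathbb R^d$ can be covered by $O(\delta^{-d/k})$ intervals of length $\delta$.* In particular, a smooth function on a finite-dimensional manifold maps every compact set of critical points to a thin set.

**Lemma 4.1.** *Let $K$ be thin and let $D\subset\mathbb R$ be finite. There are an open set $O\supset K$ and a locally constant function $\sigma\colon O\to\langle D\rangle$ such that*
$$\sigma(y)-\sigma(x)=y-x\qquad\text{whenever }x,y\in O\text{ and }y-x\in D.$$

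*Proof.* We may assume $0\in D=-D$. Regard the free abelian group $L=\langle D\rangle$ as a lattice in the abstract vector space $L\otimes_{\mathbb Z}\mathbb R$, and fix a norm $\|\cdot\|$ on that space. For $g\in L$, the notation $|g|$ means its absolute value as a real number.

Let $\mathcal G_\delta$ be the graph with vertex set $K$ and an edge from $x$ to $y$, labelled $d\in D$, whenever $|y-x-d|\le\delta$. The *period* of a closed path is the sum of its labels. Let $P_\delta\subset L\otimes\mathbb R$ be the span of the periods.

The subspaces $P_\delta$ shrink as $\delta$ decreases. They therefore equal a fixed subspace $P$ for all small $\delta$. We show that $P=0$.

Suppose $e=\dim P>0$, and fix a basis $h_1,\dots,h_e$ of the lattice $P\cap L$. Let $\delta$ be small, and choose a $\delta$-dense subset of $K$ with $N=N_K(\delta)$ points. Moving vertices into this subset turns a closed path of $\mathcal G_\delta$ into a closed path of $\mathcal G_{3\delta}$ with the same labels. The new path splits into closed paths of length at most $N$.

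Since $P_\delta=P_{3\delta}=P$, the periods of these short paths lie in $P$ and span it. Choose linearly independent ones $g_1,\dots,g_e$. Each is a sum of at most $N$ labels. Summing the edge inequalities around its path, we get
$$\|g_i\|\le CN,\qquad |g_i|\le3\delta N,$$
with $C$ independent of $\delta$.

Write $g_i=\sum_ja_{ij}h_j$. The integer matrix $(a_{ij})$ has entries of size $O(N)$ and determinant of absolute value at least $1$. Read these equations in $\mathbb R$ and apply Cramer's rule:
$$|h_1|\le C'N^{e-1}\cdot\delta N=C'\delta\,N_K(\delta)^e.$$
The right side tends to $0$ because $K$ is thin. But $h_1$ is a fixed nonzero real number. This contradiction proves $P=0$.

Fix $\delta$ with $P_\delta=0$. Choose a base point in each component of $\mathcal G_\delta$, and let $\sigma(x)$ be the sum of the labels along any path from the base point to $x$. This is well defined, and $\sigma(y)-\sigma(x)=d$ for each edge from $x$ to $y$ labelled $d$. In particular, $\sigma(x)=\sigma(y)$ when $|x-y|\le\delta$.

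Let $O$ be the open $\delta/2$-neighbourhood of $K$. Extend $\sigma$ to $O$ by taking its value at any point of $K$ at distance less than $\delta/2$. The extension is well defined and locally constant. If two points of $O$ differ by $d\in D$, the nearby points of $K$ are joined by an edge labelled $d$. This gives the required identity. ∎

**Corollary 4.2.** *Let $U_1,\dots,U_m$ be open subsets of a topological space, let $F_i\colon U_i\to\mathbb R$ be continuous, and let $Z_i\subset U_i$ be compact. Suppose that each $F_i(Z_i)$ is thin, and that on overlaps the differences $F_i-F_j$ take values in a finite subset $D$ of a group $G\le\mathbb R$.*

*Then there are an open set $\mathcal N\supset\bigcup Z_i$ and a function $f\colon\mathcal N\to\mathbb R$ that is locally of the form $F_i-g$ with $g\in G$.*

*Proof.* Apply Lemma 4.1 to $K=\bigcup F_i(Z_i)$. The functions $F_i-\sigma\circ F_i$ on the open sets $F_i^{-1}(O)$ agree on overlaps. ∎

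## 5. Proof of Theorem A

### The input from Floer theory

Fix $H$ and an $\omega$-compatible almost complex structure $J$. Choose nondegenerate Floer data $(H_k,J_k)$ converging rapidly to $(H,J)$ in $C^\infty$. Choose continuation data between consecutive terms that converge rapidly to the constant data $(H,J)$, uniformly with all derivatives. Interpolation with a fixed cutoff function, perturbed slightly if necessary, has this property.

We use the following standard facts, in which $\delta_k$ is a summable sequence.

* **(F1)** Each $C^k=CF(H_k)$ is a filtered Floer–Novikov complex in the sense of [U]. The continuation maps $\Phi_k\colon C^k\to C^{k+1}$ induce the canonical identifications on homology, and $\rho(H;a)=\lim\rho(H_k;a)$.
* **(F2)** There are reverse continuation maps $\bar\Phi_k$ and chain homotopies from $\Phi_k\bar\Phi_k$ to the identity. These homotopies, and the maps $\Phi_k$ and $\bar\Phi_k$, have shift at most $\delta_k$.
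* **(F3)** If $\bar y$ has nonzero coefficient in $\partial_k\bar x$ or $\Phi_k\bar x$, then there is a corresponding broken Floer or continuation trajectory from $\bar x$ to $\bar y$, possibly with sphere bubbles. Its total energy is at most the action of $\bar x$, minus the action of $\bar y$, plus $\delta_k$.

The shift bounds are the usual energy estimates. Property (F3) is the energy identity together with the fact that an empty compactified moduli space contributes zero.

These facts hold for the classical construction on semipositive manifolds [HS]. On general closed manifolds they hold for the virtual constructions over $\mathbb Q$ [FO, LT, P], and over $\mathbb Z$, hence over any $R$ [BX]. Nothing else about these constructions is used.

### A single-valued action near the orbits

Let $\mathcal L$ be the space of smooth contractible loops, with the $C^1$ topology. Let $\mathcal P\subset\mathcal L$ be the compact set of contractible 1-periodic orbits of $H$. A *branch of the action* is the composition of $\mathcal A_H$ with a continuous local choice of cappings.

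**Lemma 5.1.** *There are an open neighbourhood $\mathcal N\subset\mathcal L$ of $\mathcal P$ and a function $f\colon\mathcal N\to\mathbb R$ that is locally a branch of the action.*

*Proof.* Fix a Riemannian metric on $M$ and a number $r>0$ much smaller than its convexity radius. Choose capped orbits $\bar\gamma_1,\dots,\bar\gamma_m$ such that the compact sets
$$Z_i=\{\gamma\in\mathcal P:d_{C^0}(\gamma,\gamma_i)\le r\}$$
cover $\mathcal P$. Let $U_i\subset\mathcal L$ be the open $C^0$-ball of radius $2r$ about $\gamma_i$.

Cap each $\gamma\in U_i$ by attaching the short geodesic cylinder to the capping of $\gamma_i$. This gives a branch $F_i$ of the action on $U_i$. For $\gamma\in U_i\cap U_j$, the three short cylinders between $\gamma_i$, $\gamma_j$ and $\gamma$ bound a family of small triangles. So $F_i-F_j$ is constant on $U_i\cap U_j$, with value in $G$.

To apply Corollary 4.2, it remains to show that $F_i(Z_i)$ is thin. Let $\varphi^t$ be the Hamiltonian flow. Let $\chi\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. For $p\in M$ near the compact set $\{\gamma(0):\gamma\in Z_i\}$, put
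$$\gamma_p(t)=\varphi^t\Big(\exp_p\big(\chi(t)\exp_p^{-1}((\varphi^1)^{-1}(p))\big)\Big).$$
This is a smooth family of smooth loops in $U_i$, and $\gamma_{\gamma(0)}=\gamma$ for $\gamma\in Z_i$.

Periodic orbits are critical points of the action. So the smooth function $p\mapsto F_i(\gamma_p)$ is critical at $\gamma(0)$ for every $\gamma\in Z_i$. By Yomdin's theorem, $F_i(Z_i)$ is thin. ∎

Since $G$ is countable, the proof also recovers the fact that $\operatorname{Spec}(H)=\bigcup_iF_i(Z_i)+G$ has measure zero.

For a capped loop $\bar x$ lying over $x\in\mathcal N$, define its *label* by
$$\operatorname{lab}(\bar x)=f(x)-\mathcal A_H(\bar x)\in G.$$
The label is locally constant on the covering space, and
$$\operatorname{lab}(g\cdot\bar x)=\operatorname{lab}(\bar x)+\omega(g)\qquad(g\in\Gamma).$$

By the Arzelà–Ascoli theorem, any sequence of contractible orbits of $H_k$, with $k\to\infty$, has a subsequence converging to an element of $\mathcal P$. So for large $k$ all these orbits lie in $\mathcal N$, and their cappings have labels.

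**Lemma 5.2.** *There is $\varepsilon>0$ such that the following holds for all large $k$. If $\bar y$ occurs in $\partial_k\bar x$ or $\Phi_k\bar x$, and $\operatorname{lab}(\bar y)\ne\operatorname{lab}(\bar x)$, then the action drops by at least $\varepsilon$ from $\bar x$ to $\bar y$.*

*Proof.* Suppose not. By (F3), along a subsequence of $k$ there are broken trajectories whose total energy tends to $0$ and whose two ends have different labels.

The areas of nonconstant holomorphic spheres have a positive lower bound, uniform for almost complex structures near $J$. So eventually these trajectories have no nonconstant sphere components.

The label is constant along any path of capped loops lying over $\mathcal N$. Each trajectory must therefore contain a cylinder $u_k$ with $u_k(s_k,\cdot)\notin\mathcal N$ for some $s_k$. Translate so that $s_k=0$. The translated data still converge to $(H,J)$.

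Since the energies tend to zero, no bubbling occurs. By elliptic compactness, a subsequence of $u_k$ converges in $C^\infty_{\mathrm{loc}}$ to a zero-energy solution of the Floer equation for $(H,J)$. Such a solution is independent of $s$ and is an element of $\mathcal P$. Hence $u_k(0,\cdot)\in\mathcal N$ for large $k$ in the subsequence, a contradiction. ∎

### Spectrality

Discard finitely many $k$ so that Lemma 5.2 applies to all of them. As in [U, §3], split $\Gamma\cong\ker\omega\oplus G$. The Novikov ring is then $A((G))$, where $A=R[\ker\omega]$ is Noetherian.

Give each orbit of $H_k$ a capping of label zero. These capped orbits form a basis of $C^k$, regarded as an ungraded complex. Their $A$-span $V^k$ is the $R$-span of all capped orbits of label zero, and $C^k=V^k((G))$.

Define $d_k$ and $\phi_k$ by keeping only those coefficients of $\partial_k$ and $\Phi_k$ that join capped orbits with equal labels. These maps are $\Gamma$-equivariant. By the Novikov finiteness condition they send $V^k$ into $V^k$ and $V^{k+1}$ respectively, so they are constant.

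Lemma 5.2 and (F2) now give (L1) and (L2). Property (L3) follows from (F2) by taking $z'=\bar\Phi_kz$.

The level of a basis element $\bar x$ differs from $f(x)$ by at most $\|H_k-H\|_{C^0}$. The set $\Sigma$ of limits of basis levels is therefore contained in $f(\mathcal P)$. This is a compact subset of $\operatorname{Spec}(H)$, so it is nowhere dense. Theorem 3.1 gives
$$\rho(H;a)\in f(\mathcal P)+G=\operatorname{Spec}(H).$$

### The index bound

Recall that the mean index is continuous in the linearized flow, and differs from the Conley–Zehnder index by at most $n$ [SZ].

Let $\Gamma_0=\ker c_1\subset\Gamma$. The homomorphism $\omega$ maps $\Gamma_0$ isomorphically onto a subgroup $G_0\subset G$. Fix a set $\mathcal T\subset G$ of representatives for $G/G_0$.

The cappings of index $i$ of a given orbit, if there are any, form a single $\Gamma_0$-orbit. Exactly one of them has its label in $\mathcal T$. These cappings form a basis of $CF_i(H_k)$ over $R((G_0))$. The maps $d_k$ and $\phi_k$ preserve labels, so they are also constant for these bases. Thus (L1)–(L3) hold for the graded complexes, with $(R,G_0)$ in place of $(A,G)$.

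To identify $\Sigma_i$, consider basis elements $\bar x_k$ of index $i$, with $k\to\infty$ along a subsequence. Passing to a further subsequence, we have $x_k\to x\in\mathcal P$. Fix a capping $\bar x$ of $x$, and transport it along short cylinders to cappings $\tilde x_k$ of $x_k$. Write $\bar x_k=g_k\cdot\tilde x_k$ with $g_k\in\Gamma$.

The indices of the $\tilde x_k$ are bounded, so the integers $c_1(g_k)$ are bounded. We may assume they are constant. For large $k$, the labels
$$\operatorname{lab}(\bar x_k)=\operatorname{lab}(\bar x)+\omega(g_k)$$
then lie in $\mathcal T$ and in a single coset of $G_0$, so they are constant too. Thus $g_k$ is eventually a fixed element $g$, and $\bar x_k\to g\cdot\bar x$.

It follows that every point of $\Sigma_i$ is the action of a capped orbit of $H$ with $|\hat\mu-i|\le n$. In particular, each closed set $\Sigma_i$ has measure zero and is nowhere dense. Theorem 3.1 gives $\rho(H;a)\in\Sigma_j+G_0$. Recapping by $\Gamma_0$ does not change the mean index, so Theorem A follows. ∎

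## 6. Proof of Theorem B

Take an abelian cover on which $\beta$ lifts to $dF$. For part (1), the maximal abelian cover will do. Let $G$ be the group of periods of $\beta$, and let $Z$ be its zero set.

Cover $Z$ by finitely many small convex balls $U_i$, and write $Z=\bigcup Z_i$ with $Z_i\subset U_i$ compact. Let $F_i$ be a branch of $F$ on $U_i$. The differences $F_i-F_j$ are constants in $G$, and each $F_i(Z_i)$ is thin by Yomdin's theorem. Corollary 4.2 gives a function $f$ on a neighbourhood $\mathcal N$ of $Z$ that is locally a branch of $F$. In particular $df=\beta$, which proves (1).

For (2), choose functions $h_k\to0$ rapidly in $C^\infty(X)$ such that the forms $\beta+dh_k$ have nondegenerate zeros. Choose generic metrics converging rapidly to a fixed metric. By definition,
$$\rho(F;a)=\lim_k\rho(F+h_k;a).$$
The Novikov complexes of the functions $F+h_k$ satisfy (F1)–(F3), with gradient lines in place of Floer cylinders and with no bubbles.

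Label a point $\bar x$ lying over $x\in\mathcal N$ by $f(x)-F(\bar x)$. The proof of Lemma 5.2 applies: gradient or continuation lines with $k\to\infty$ and energy tending to zero have a subsequence converging locally to a constant path in $Z$.

Use the lifts of label zero as bases, exactly as in §5. Theorem 3.1 gives $\rho(F;a)\in f(Z)+G$, which is the set of critical values of $F$. ∎
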